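# Exponential mixing and the Bernoulli property for matrix equilibrium states, without invertibility or bunching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morris proved that totally ergodic generalised matrix equilibrium states are $\psi$-mixing, and asked whether the rate is exponential. We prove that it is, and we allow the matrices to be singular. For arbitrary Hölder matrix cocycles, with no invertibility, irreducibility or fibre-bunching hypothesis, we prove that there are finitely many ergodic equilibrium states. Up to a finite period, each is weak Bernoulli at an exponential rate.

## 1. Introduction

Let $\sigma$ be the shift on $\Sigma=\{1,\dots,N\}^{\mathbb Z}$. For a matrix-valued or operator-valued function $M$ on $\Sigma$ and an invariant probability measure $\nu$, put
$$M_n(x)=M(\sigma^{n-1}x)\cdots M(x),\qquad \lambda(M,\nu)=\lim_{n\to\infty}\frac1n\int\log\|M_n\|\,d\nu\in[-\infty,\infty).$$
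Fix Hölder maps $M^j:\Sigma\to \operatorname{Mat}_{d_j}(\mathbb R)$ and numbers $\beta_j>0$, for $1\le j\le k$. Writing $\operatorname{ent}$ for entropy, let
$$P=\sup_\nu\Big(\operatorname{ent}(\nu)+\sum_j\beta_j\lambda(M^j,\nu)\Big).$$
We assume $P>-\infty$, which is automatic for invertible matrices. An *equilibrium state* is a measure attaining the supremum. A cocycle is *one-step* if it depends only on $x_0$. After transposition, the natural extensions of Morris's generalised matrix equilibrium states are exactly the equilibrium states of invertible one-step cocycles.

For an invariant measure $\mu$ and words $u,v$, put
$$\Delta_n(u,v)=\big|\mu([u]\cap\sigma^{-|u|-n}[v])-\mu[u]\mu[v]\big|.$$

### Previous results

For one-step cocycles, finiteness of the set of ergodic equilibrium states was proved by Feng and Käenmäki [FK] when $k=1$, and by Bochi and Morris [BM] for all $k$ when the matrices are invertible. In the latter setting Morris [M] proved that totally ergodic equilibrium states are $\psi$-mixing, hence Bernoulli. His proof gives no rate.

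Piraino [Pi] obtained an exponential rate for $k=1$ in two situations. One is that of invertible, strongly irreducible, proximal tuples, using [GL]. The other is that of tuples acting primitively on a cone, which covers even integer $\beta_1$ under a primitivity hypothesis.

For Hölder cocycles, Park [Pa] proved uniqueness of the equilibrium state for typical fibre-bunched cocycles, and Butler and Park [BP] treated $\mathrm{GL}_2$-cocycles with holonomies. For typical fibre-bunched cocycles, Call and Park [CP] proved the Bernoulli property and Mohammadpour and Varandas [MV] proved $\psi$-mixing. Morris [M, §1] singled out the removal of fibre bunching as a substantial obstacle. See also [A] on Bernoullicity of unique equilibrium measures and differentiability of pressure.

### New results

**Theorem A.** *Suppose the $M^j$ are one-step, not necessarily invertible. For every totally ergodic equilibrium state $\mu$ there are $C>0$ and $\gamma\in(0,1)$ such that*
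$$\Delta_n(u,v)\le C\gamma^n\mu[u]\mu[v]\qquad\text{for all }u,v\text{ and }n\ge0.$$

This answers the question following Theorem 1 of [M].

**Theorem B.** *Let the $M^j$ be arbitrary Hölder matrix cocycles.*

1. *There are only finitely many ergodic equilibrium states.*
2. *For every totally ergodic equilibrium state $\mu$ there are $C>0$ and $\gamma\in(0,1)$ such that*
$$\sum_{|u|=l,\ |v|=m}\Delta_n(u,v)\le C\gamma^n\qquad\text{for all }l,m,n.$$
*In particular $\mu$ is isomorphic to a Bernoulli shift (possibly on one symbol).*
3. *Every ergodic equilibrium state is, for some $p\geq1$, the average of $p$ totally ergodic equilibrium states of the cocycles $M^j_p$ over $\sigma^p$. It is isomorphic to the product of a Bernoulli shift and a rotation on $p$ points.*

Both theorems also hold on subshifts of finite type. Extend the cocycles to the full shift and adjoin the one-step cocycle given by $A_ae_b=e_a$ if $ba$ is allowed and $A_ae_b=0$ otherwise.

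Section 7 applies Theorem B to non-conformal repellers. It also shows that $\psi$-mixing can fail in the generality of Theorem B.

### Method

We replace Hölder cocycles by one-step cocycles of operators (§2) and determine the conditional probabilities of an equilibrium state (§3). The main step (§4) modifies the potential so that a given ergodic equilibrium state becomes the only one. Uniqueness then forces a transfer operator to be quasi-compact (§5).

The exterior-power reduction in §2 is from [M]. Transfer operators on homogeneous functions are used as in [GL, Pi]. The function $h$ in Proposition 4 is a Snell envelope, as in optimal stopping.

## 2. Operator cocycles

Constants $C,c>0$ and $\gamma\in(0,1)$ may change from line to line. We write $x|n=x_0\cdots x_{n-1}$. The *past* of $x$ is $(x_i)_{i<0}$. For a one-step cocycle, $A_{a_1\cdots a_n}=A_{a_n}\cdots A_{a_1}$. We use two standard facts.

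**(F1)** For a submultiplicative function $\Phi\geq0$ on words, the *pressure* $\lim\frac1n\log\sum_{|w|=n}\Phi(w)$ equals the maximum over $\nu$ of $\operatorname{ent}(\nu)+\lim\frac1n\int\log\Phi(x|n)\,d\nu$ [CFH]. Both terms are upper semicontinuous in $\nu$ and respect ergodic decomposition.

**(F2)** If $v$ is finite and measurable, and $v\circ\sigma-v$ is bounded above by an integrable function, then $v\circ\sigma-v$ is integrable with integral zero.

### Rank and the Oseledets theorem

Let $T$ be a bounded operator on a real Banach space. Let $a_r(T)$ be its distance to the operators of rank at most $r$. Let $\chi(T)$ be the infimum of those $\delta$ for which the image of the unit ball has a finite cover by sets of diameter at most $\delta$. Put
$$\omega(T)=\sup_{\|z\|,\|z'\|\le1}\|Tz\|\operatorname{dist}(Tz',\mathbb RTz)\le\|T\|^2.$$
The function $\chi$ is submultiplicative, and $\chi\le2a_r$. None of $\|T\|,\chi(T),\omega(T)$ increases on passing to a *subquotient*, that is, a quotient of one closed invariant subspace by another.

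**Lemma 1.** *The function $2\omega$ is submultiplicative, and $\omega(T)\le6\|T\|a_1(T)$. Suppose $\|z\|\le1$ and $Tz\ne0$. Let $u=Tz/\|Tz\|$ and let $u^*$ be a norming functional for $u$. Then*
$$\|T-u\otimes(u^*\circ T)\|\le2\omega(T)/\|Tz\|.$$
*In particular $\|T\|a_1(T)\le2\omega(T)$.*

*Proof.* The supremum of $|b(y,y')|$ over alternating bilinear forms of norm at most one is at most $\|y\|\operatorname{dist}(y',\mathbb Ry)$. By Hahn–Banach it is at least half this number. So the norm of $T$ acting on alternating forms lies between $\omega(T)/2$ and $\omega(T)$, which gives submultiplicativity.

If $T=R+S$ with $\operatorname{rank}R\le1$ and $\|S\|\le\|T\|$, then $b(Tz,Tz')=b(Sz,Tz')+b(Rz,Sz')$. This gives the second assertion. The displayed inequality holds because $u\otimes u^*$ is a norm-one projection onto $\mathbb Ru$. ∎

Let $M$ be a norm-continuous operator cocycle and $\nu$ an ergodic measure with $\lambda=\lambda(M,\nu)>-\infty$. We say that, at $\nu$, the cocycle $M$

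- is *quasi-compact* if $\lim\frac1n\log\chi(M_n)<\lambda$ a.e.;
- has *rank at most $r$* if $\nu\{a_r(M_n)\le e^{n(\lambda-c)}\}\to1$ for some $c>0$;
- is *simple* if it has rank at most one.

Finite rank implies quasi-compactness. By Lemma 1, simplicity is equivalent to $\lim\frac1n\log\omega(M_n)<2\lambda$ a.e. Thus quasi-compactness and simplicity pass to subquotients with the same exponent.

We use the semi-invertible Oseledets theorem [FLQ], which extends [T], in the following form. If $M$ is quasi-compact at $\nu$, there are projections $\pi(x)$ onto spaces $E(x)$ of constant, finite, positive dimension such that, a.e., $M(x)\pi(x)=\pi(\sigma x)M(x)$ and
$$\|M_n(x)(1-\pi(x))\|=O(e^{n(\lambda-c)}),\qquad \|M_n(x)z\|=e^{n\lambda+o(n)}\|z\|\ \text{ uniformly on }E(x).\tag{1}$$
The map $\pi$ is measurable and has separable range off a null set.

If $M$ is simple, (1) forces $\dim E(x)=1$. Choose measurably a unit vector $\xi(x)\in E(x)$ and a unit functional $\eta(x)$ with kernel $\ker\pi(x)$. Then $\eta(x)(\xi(x))\ne0$, and for suitable signs
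$$\varepsilon_n(x):=\Big\|\frac{M_n(x)}{\|M_n(x)\|}\pm\xi(\sigma^nx)\otimes\eta(x)\Big\|\longrightarrow0\quad\text{a.e.}\tag{2}$$

For a one-step cocycle $A$, we may and do take $\xi$ to depend only on the past. Indeed, choose unit vectors $z_w$ with $\|A_wz_w\|\ge\|A_w\|/2$. By (2) and invariance, the lines $\mathbb RA_wz_w$ with $w=x_{-n}\cdots x_{-1}$ converge in probability to $E(x)$.

### Reduction to one-step cocycles

**Lemma 2.** *For every Hölder matrix cocycle $M$ there is a one-step cocycle $A$ on a Banach space such that, for every ergodic $\nu$, we have $\lambda(A,\nu)=\lambda(M,\nu)$, and $A$ has rank at most $r$ at $\nu$ whenever $M$ does.*

*Proof.* We define two operations on Hölder cocycles $M$ acting on an arbitrary Banach space $H$.

Choose $\theta<1$ such that $\|M(x)-M(x')\|\le C\theta^{2n}$ whenever $x_i=x'_i$ for $|i|<n$. Give one-sided sequences the metric $\theta^m$, where $m$ is the length of the common prefix. Let $\widehat H$ be the space of $H$-valued Lipschitz functions of one-sided sequences, normed by supremum plus Lipschitz constant. Define
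$$(\widehat M(x)z)(t)=M(\cdots x_{-1}x_0t)\,z(x_0t),$$
where $x_0$ stays in position zero in the argument of $M$. Since $\min(\theta^{2n},\theta^{2m})\le\theta^{n+m}$, the cocycle $\widehat M$ is Hölder in operator norm. It depends only on coordinates $i\le0$. If $M$ depends only on coordinates $i\ge0$, then $\widehat M$ is one-step.

Let $J:H\to\widehat H$ be the inclusion of the constants, and let $R_xz=z(x_0x_1\cdots)$. Then $R_xJ=1$ and $R_{\sigma^nx}\widehat M_n(x)=M_n(x)R_x$. In particular $\|M_n\|\le\|\widehat M_n\|$.

We have $(\widehat M_n(x)z)(t)=G(t)z((x|n)t)$ for an operator-valued function $G$. Testing on constants shows that the supremum and the Lipschitz constant of $G$ are at most $\|\widehat M_n(x)\|$. Hence
$$\|\widehat M_n(x)(1-JR_x)\|\le3\theta^n\|\widehat M_n(x)\|.$$
Insert $JR_{\sigma^nx}+(1-JR_{\sigma^nx})$ in the middle of $\widehat M_{2n}(x)$. This gives
$$a_r(\widehat M_{2n}(x))\le\|\widehat M_n(\sigma^nx)\|\Big(a_r(M_n(x))+3\theta^n\|\widehat M_n(x)\|\Big).$$
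Take exponential growth rates in probability. The case $r=0$ gives $\lambda(\widehat M,\nu)\le\max\{\lambda(M,\nu),\lambda(\widehat M,\nu)+\log\theta\}$, so the two exponents agree. The general case shows that rank at most $r$ is preserved.

The second operation is $M^\dagger(x)=M(\bar x)^*$, where $\bar x_i=x_{-i}$. Since $M^\dagger_n(x)=M_n(\sigma^{1-n}\bar x)^*$, it preserves exponents and rank bounds, with $\nu$ replaced by its time reversal.

Apply $\widehat{\ \ },\ \dagger,\ \widehat{\ \ },\ \dagger$ in that order. ∎

A *system* is a finite family of one-step cocycles $A^j$ on Banach spaces $H_j$, with weights $\beta_j>0$, such that

- $\Phi(w)=\prod_j\|A^j_w\|^{\beta_j}$ has pressure zero, so that $Z_n:=\sum_{|w|=n}\Phi(w)=e^{o(n)}$;
- each $A^j$ has finite rank at every ergodic equilibrium state.

An ergodic equilibrium state of a system is *simple* if every $A^j$ is simple at it.

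**Reduction.** In the setting of §1, multiply $M^1$ by a scalar so that $P=0$. Let $\mu$ be an ergodic equilibrium state, and let $\ell_j$ be the multiplicity of the top Lyapunov exponent of $M^j$ at $\mu$. Replace $(M^j,\beta_j)$ by $(\wedge^{\ell_j}M^j,\beta_j/\ell_j)$. This does not increase the functional defining $P$, and it preserves its value at $\mu$. The new cocycles are simple at $\mu$.

By Lemma 2, $\mu$ is therefore a simple equilibrium state of a system that depends only on $(\ell_1,\dots,\ell_k)$. There are finitely many such vectors. In the one-step case we omit Lemma 2, and the system is finite-dimensional.

## 3. Conditional probabilities

Fix a system. Operators act coordinatewise on tuples $\zeta\in\prod H_j$ and $\eta\in\prod H_j^*$. Put
$$|\zeta|=\prod_j\|\zeta_j\|^{\beta_j},\qquad |\eta|=\prod_j\|\eta_j\|^{\beta_j},\qquad[\zeta,\eta]=\prod_j|\eta_j(\zeta_j)|^{\beta_j}.$$
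Let $D$ and $D^*$ be the products of the closed unit balls, with the maximum metric.

A *rescaling* of $\zeta$ is a tuple $(t_j\zeta_j)_j$ with $t_j\in\mathbb R$. A *cone* is a set of tuples invariant under rescalings and under every $A_a$. A function $F$ on a cone is *homogeneous* if rescaling multiplies it by $\prod|t_j|^{\beta_j}$. Define
$$L_wF=F\circ A_w,\qquad L=\sum_aL_a.$$
Then $L_{uv}=L_uL_v$.

For an ergodic measure $\nu$, let $\nu_x$ be the conditional law of $x_0x_1\cdots$ given the past of $x$. For a.e. $x$ it is carried by $\nu$-generic sequences. The functions $p^\nu_n(x)=\nu_x[x|n]$ form a multiplicative cocycle, and $\int\log p_1^\nu\,d\nu=-\operatorname{ent}(\nu)$.

Let $\mu$ be a simple equilibrium state, with tuples $\xi(x),\eta(x)$ as in (2). The function $\log|A_{x_0}\xi(x)|$ is bounded above. By (1), its Birkhoff averages tend to $\sum\beta_j\lambda(A^j,\mu)=-\operatorname{ent}(\mu)$, so it is integrable. Hence $g(x)=\log\big(|A_{x_0}\xi(x)|/p_1^\mu(x)\big)$ and its Birkhoff sums $S_ng$ satisfy
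$$\int g\,d\mu=0,\qquad e^{S_ng(x)}=|A_{x|n}\xi(x)|/p_n^\mu(x).\tag{3}$$

We will also use the following consequence of invariance.

**(†)** Fix a conull set of pasts. For a.e. $x$ and every $w$ with $\mu_x[w]>0$, appending $w$ to the past of $x$ gives a past in this set. At that past, $\xi$ is a rescaling of $A_w\xi(x)$.

**Lemma 3.** *Let $h$ be a homogeneous Borel function with values in $[0,\infty]$, defined on a cone containing a.e. $\xi(x)$. Suppose that $Lh\le h$, and that $h(\xi(x))$ is a.e. finite and not a.e. zero. Then, for a.e. $x$, we have $h(\xi(x))>0$ and*
$$\mu_x[w]=\frac{h(A_w\xi(x))}{h(\xi(x))}\quad\text{for every word }w.\tag{4}$$

*Proof.* The set where $h\circ\xi=0$ is forward invariant, hence null. Put $v=\log h\circ\xi$ and $q_a(x)=h(A_a\xi(x))/h(\xi(x))$. The $q_a$ depend only on the past, and $\sum_aq_a\le1$. Thus $r(x)=q_{x_0}(x)/p_1^\mu(x)$ satisfies $\int r\,d\mu\le1$.

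Also $\log r=g+v\circ\sigma-v$ and $\log r\le-\log p_1^\mu$. By (F2), $\int\log r\,d\mu=0$. Since $\log r\le r-1$ with equality only at $1$, we get $r=1$ a.e.

So $q_a(x)=\mu_x[a]$ whenever $\mu_x[a]>0$. These terms sum to one, so the other $q_a(x)$ vanish. Now (4) follows by induction, using (†) and $Lh\le h$. ∎

**Proposition 4.** *Fix $\theta\in(0,1]$ with $\theta\|A_a^j\|\le1$ for all $a,j$. There is a finite measure $\mu'$ equivalent to $\mu$ with the following property. Define a finite measure $\varrho$ on $D^*$ and a function $f$ by*
$$\varrho=\sum_u(2N)^{-|u|}\big(\theta^{|u|}A_u^*\eta(\cdot)\big)_*\mu',\qquad f(\zeta)=\int[\zeta,\eta]\,d\varrho(\eta),$$
*where the sum includes the empty word. Then for a.e. $x$ there is $C(x)<\infty$ such that*
$$f(A_w\xi(x))\le C(x)\,\mu_x[w]\quad\text{for every word }w.\tag{5}$$

*Proof.* **Step 1: good words.** Choose $(\xi^0,\eta^0)$ in the support of the law of $(\xi(x),\eta(x))$ with $\kappa=\min_j|\eta_j^0(\xi_j^0)|>0$. Put $\varepsilon=\kappa^2/8$. Call a nonempty word $w$ *good* if, for each $j$, the operator $A_w^j$ is nonzero and $A_w^j/\|A_w^j\|$ is within $\varepsilon$ of $\pm\xi_j^0\otimes\eta_j^0$.

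An operator within $\varepsilon$ of $\pm\xi_j^0\otimes\eta_j^0$ preserves the set $\{z:|\eta_j^0(z)|\ge\kappa\|z\|/2\}$. On this set it multiplies $|\eta_j^0(z)|$ by at least $\kappa/2$. So there is $c_0>0$ such that, for good words $w_i$,
$$\Phi(w_1\cdots w_r)\ge c_0^r\prod_i\Phi(w_i).$$
If $\mathcal S$ is a finite prefix-free set of good words, its $r$-fold concatenations are distinct and have length $O(r)$. Since $Z_n=e^{o(n)}$, it follows that $\sum_{w\in\mathcal S}\Phi(w)\le1/c_0$.

Let $Q(u)$ be the supremum of these sums over such sets $\mathcal S$ whose words all begin with $u$. Then $\sum_aQ(ua)\le Q(u)\le 1/c_0$. Conditionally on the past, $Q(x|n)/p_n^\mu(x)$ is a nonnegative supermartingale. Hence
$$Q^*(x):=\sup_nQ(x|n)/p_n^\mu(x)<\infty\quad\text{a.e.}$$

**Step 2: a finite superharmonic function.** Let $U$ be the open set of tuples $\zeta$ for which every $\zeta_j$ is nonzero and $\zeta_j/\|\zeta_j\|$ is at distance less than $\varepsilon/3$ from $\pm\xi_j^0$. Put $h_0(\zeta)=|\zeta|1_U(\zeta)$ and
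$$h_m=\max_{\mathcal S}\sum_{w\in\mathcal S}L_wh_0,\qquad h=\sup_mh_m.$$
Here $\mathcal S$ ranges over prefix-free sets of words of length at most $m$, including the set consisting of the empty word. Since $Lh_m\le h_{m+1}$, we have $Lh\le h$.

The set $G=\{x:\|\eta(x)-\eta^0\|<\varepsilon/3\}$ has positive measure. Let $r_m(x)$ be the least nonzero number among the $\|A_w^j\xi_j(x)\|$ with $|w|\le m$. Let $\varepsilon_n(x)$ be the maximum over $j$ of the errors in (2).

Suppose that $x\in G$ and that $\varepsilon_n(x)/r_m(\sigma^nx)$ is smaller than a suitable constant depending on $m$. By (2), whenever $|w|\le m$ and $A_w\xi(\sigma^nx)\in U$, the word $(x|n)w$ is good and
$$\Phi((x|n)w)\ge\tfrac12\Phi(x|n)\,|A_w\xi(\sigma^nx)|.$$
Summing over a prefix-free set and using (3), we obtain
$$e^{S_ng(x)}h_m(\xi(\sigma^nx))\le2Q^*(x).\tag{6}$$
Since $\varepsilon_n(x)\to0$ and $r_m>0$, Birkhoff's theorem shows that for a.e. $x\in G$ and each $m$, (6) holds for a set of $n$ of density one. For $m=0$ it holds for all large $n$, because $r_0=1$.

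The case $m=0$ shows that
$$v(x)=\sup\{S_ng(x):n\ge0,\ \xi(\sigma^nx)\in U\}$$
is finite a.e. on $G$. Almost every orbit enters $G$, so $v$ is finite a.e. Clearly $v\ge g+v\circ\sigma$. By (F2) and (3), equality holds a.e.

Now (6) reads $(e^{-v}h_m\circ\xi)(\sigma^nx)\le2Q^*(x)e^{-v(x)}$. By Birkhoff's theorem, $h_m\circ\xi\le Ce^v$ a.e., with $C$ independent of $m$. Thus $h\circ\xi$ is finite a.e. It is positive when $\xi\in U$, so Lemma 3 applies to $h$.

**Step 3: a lower bound.** For any $\zeta$ and $n$,
$$h(\zeta)\ge L^nh_0(\zeta)\ge\int h_0(A_{x|n}\zeta)/p_n^\mu(x)\,d\mu(x).$$
Define $U'$ as $U$ was defined, with $\varepsilon/4$ in place of $\varepsilon/3$. By (2) and (3), for a.e. $x$ and all large $n$ the integrand is at least
$$\tfrac12[\zeta,\eta(x)]\,e^{v(x)-v(\sigma^nx)}1_{U'}(\xi(\sigma^nx)).$$
Average over $n$, and apply Birkhoff's theorem and Fatou's lemma. This gives $h(\zeta)\ge\int[\zeta,\eta(x)]\,d\mu'(x)$, where $\mu'=c\min(1,e^v)\mu$ and $c$ does not depend on $\zeta$.

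Therefore $f\le\sum_n(2N)^{-n}L^nh\le2h$, and (5) follows from (4). ∎

We record some properties of this construction. The function $f$ is homogeneous and is Hölder on $D$. Since $\eta^0$ lies in the support of $\varrho$, we have $f(\xi(x))>0$ on a set of positive measure. Finally,
$$(\theta A_a^*)_*\varrho\le2N\varrho,\qquad\text{and so}\qquad L_af\le Cf.\tag{7}$$

## 4. Isolating an equilibrium state

Let $V_j$ be finite-dimensional normed spaces. A *box* is a product $W=\prod W_j$ of subspaces $W_j\subset V_j$. For $\eta\in\prod V_j^*$, put $|\eta|_W=\prod_j\|\eta_j|_{W_j}\|^{\beta_j}$. Define $|\zeta|_{W'}$ dually for boxes $W'\subset\prod V_j^*$.

For each pair $W,W'$ there is $C$ such that every $\zeta\in W$ has a representative $\tilde\zeta\in W$ satisfying
$$\eta_j(\tilde\zeta_j)=\eta_j(\zeta_j)\ \text{ for all }\eta\in W'\text{ and all }j,\qquad|\tilde\zeta|\le C|\zeta|_{W'}.\tag{8}$$
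To obtain it, use a linear right inverse of the map $W_j\to(W_j')^*$ on its image. In particular, $[\zeta,\eta]\le C|\zeta|_{W'}|\eta|_W$ on $W\times W'$.

**Lemma 5.** *Let $m$ be a finite measure of bounded support on $\prod V_j$. There is a finite family $\mathcal W$ of boxes whose union carries $m$, such that*
$$|\eta|_W\le C\int[\zeta,\eta]\,dm(\zeta)\qquad\text{for all }W\in\mathcal W\text{ and all }\eta.$$
*If $m$ is purely atomic, the integral may be restricted to finitely many atoms. Every tuple $T$ of linear maps with $T_*m\ll m$ maps each member of $\mathcal W$ into a member of $\mathcal W$.*

*Proof.* Finite unions of boxes are algebraic sets, and this class is closed under finite intersections. By Noetherianity there is a smallest such union $\mathcal Z$ carrying $m$. Write it irredundantly as $\bigcup_{W\in\mathcal W}W$. Recall that a real vector space is not a finite union of proper subspaces.

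Suppose $|\eta|_W>0$ but $\int_W[\zeta,\eta]\,dm=0$. Then $W$ could be replaced by the proper sub-boxes $\{\zeta\in W:\eta_j(\zeta_j)=0\}$, contradicting minimality. Homogeneity and compactness of the unit spheres of the $W_j^*$ now give the inequality. Compactness also gives the assertion about atoms.

Finally, $T^{-1}\mathcal Z$ is a finite union of boxes carrying $m$. So $TW\subset\mathcal Z$, and $TW$ lies in one member of $\mathcal W$. ∎

Keep $\mu,\varrho,f$ as in §3. Choose countably many points $x^i$ such that (5) holds at $x^i$, the measure $\mu_{x^i}$ is carried by $\mu$-generic sequences, and the $\xi(x^i)$ form a dense subset of the support of the law of $\xi$. Put
$$\mathcal X=\{A_u\xi(x^i):i\ge1,\ u\text{ a word, possibly empty}\}.$$

**Proposition 6.** *Let $\nu\ne\mu$ be an ergodic equilibrium state, not necessarily simple. For $\nu$-a.e. $x$ and every $\zeta\in\mathcal X$,*
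$$\limsup_n\frac1n\log f(A_{x|n}\zeta)<\sum_j\beta_j\lambda(A^j,\nu).$$

*Proof.* Write $p_n=p_n^\nu$. Since $\nu$ is an equilibrium state, $\frac1n\log p_n$ converges a.e. to the right-hand side. We must therefore show that $f(A_{x|n}\zeta)/p_n(x)$ decays exponentially.

First, it tends to zero. If $\zeta=A_u\xi(x^i)$, then (5) gives $f(A_w\zeta)\le C\mu_{x^i}[uw]$. As a function of $w$, the right-hand side defines a finite measure carried by $\mu$-generic sequences. That measure is singular to $\nu_x$, so the assertion follows from martingale convergence.

Let $\pi(x)$ be the tuple of Oseledets projections for $\nu$, with ranges $E_j(x)$. By (1), homogeneity and Hölder continuity of $f$,
$$\big|f(A_{x|n}\zeta)-f(A_{x|n}\pi(x)\zeta)\big|/p_n(x)\to0\quad\text{exponentially}.\tag{9}$$
Put $S(x)=\pi(x)\mathcal X$. Let $b_n(x)\geq0$ be the least number such that
$$f(A_{x|n}\zeta)\le b_n(x)p_n(x)f(\zeta)\quad\text{for all }\zeta\in S(x).$$
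It is finite by (7), and measurable because $\mathcal X$ is countable. Since $A_{x|n}S(x)\subset S(\sigma^nx)$, we have $b_{n+m}(x)\le b_n(x)b_m(\sigma^nx)$.

We claim that $b_n(x)\to0$ a.e. Fix $x$ and apply Lemma 5 twice. In $\prod E_j(x)$, apply it to an atomic measure whose atoms are positive multiples of all the points of $S(x)$. In $\prod E_j(x)^*$, apply it to the image of $\varrho$ under restriction. Together with (8), this gives a finite set $S_0\subset S(x)$ such that
$$[\zeta,\eta]\le C(x)f(\zeta)\sum_{\zeta'\in S_0}[\zeta',\eta]\qquad\text{for all }\zeta\in S(x)\text{ and }\varrho\text{-a.e. }\eta.$$
By (7) we may replace $\eta$ by $A_{x|n}^*\eta$. Integration then gives
$$b_n(x)\le C(x)\sum_{\zeta'\in S_0}f(A_{x|n}\zeta')/p_n(x).$$
Each of these finitely many terms tends to zero, by the first part of the proof and (9). This proves the claim.

Hence there are $n_0$ and a set of positive $\nu$-measure on which $b_n\le1/2$ for all $n\ge n_0$. Cut an orbit segment at every $n_0$-th visit to this set, leaving a last piece of length at least $n_0$. Submultiplicativity and Birkhoff's theorem show that $b_n(x)$ decays exponentially a.e. Together with (9), this proves the proposition. ∎

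Let $B_a=\bigotimes_jA_a^j$ act on the completed projective tensor product of the $H_j$. Then $\|B_w\|=\prod_j\|A_w^j\|$, so $\lambda(B,\cdot)=\sum_j\lambda(A^j,\cdot)$. Tensoring finite-rank approximations shows that $B$ has finite rank at every ergodic equilibrium state and is simple at $\mu$.

Write $\zeta^\otimes$ and $\eta^\otimes$ for the tensor products of tuples. Define
$$q_\mu(z)=\int|\eta^\otimes(z)|\,d\varrho(\eta),\qquad K_\mu=\ker q_\mu,\qquad X_\mu=\overline{\operatorname{span}}\{\zeta^\otimes:\zeta\in\mathcal X\}.$$
The seminorm $q_\mu$ is bounded. The subspaces $X_\mu$ and $K_\mu$ are closed and $B$-invariant, the latter by (7). They have two properties.

**(a)** *If $T\subset S$ are closed invariant subspaces with $X_\mu\subset S$ and $T\subset K_\mu$, then the cocycle induced on $S/T$ has exponent $\lambda(B,\mu)$ at $\mu$.*

Indeed, $q_\mu$ descends to $S/T$, and $\xi(x)^\otimes\in S$ a.e. Moreover,
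$$q_\mu(B_{x|n}\xi(x)^\otimes)=e^{n\lambda(B,\mu)+o(n)}q_\mu(\xi(\sigma^nx)^\otimes).$$
The function $q_\mu(\xi^\otimes)$ is positive wherever $f(\xi)$ is. So the last factor is bounded away from zero along a subsequence.

**(b)** *If $\nu\ne\mu$ is an ergodic equilibrium state, then for $\nu$-a.e. $x$ and all $\zeta\in\mathcal X$,*
$$\limsup_n\tfrac1n\log q_\mu(B_{x|n}\zeta^\otimes)<\lambda(B,\nu).$$

Indeed, with $b=\max(1,\beta_1,\dots,\beta_k)$, Jensen's inequality gives $q_\mu(\zeta^\otimes)\le Cf(\zeta)^{1/b}$ on $D$. Apply this to the tuple with coordinates $e^{-n(\lambda(A^j,\nu)+\delta)}A^j_{x|n}\zeta_j$, use Proposition 6, and let $\delta\downarrow0$.

**Proposition 7.** *A simple equilibrium state $\mu$ of a system is the unique equilibrium state of another system, for which it is again simple. The new system is finite-dimensional if the original one is.*

*Proof.* Let $B'$ be the cocycle induced by $B$ on $X_\mu/(X_\mu\cap K_\mu)$. On this space $q_\mu$ is a norm. By (a), $\lambda(B',\mu)=\lambda(B,\mu)$, so $B'$ is simple at $\mu$.

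Let $\nu\ne\mu$ be an ergodic equilibrium state, and suppose that $\lambda(B',\nu)=\lambda(B,\nu)$. Then $B'$ is quasi-compact at $\nu$. Its top Oseledets space $E'(x)$ is spanned by the projections of finitely many $\zeta^\otimes$ with $\zeta\in\mathcal X$. By (b) and (1),
$$\max\{q_\mu(z):z\in E'(\sigma^nx),\ \|z\|=1\}\to0\quad\nu\text{-a.e.}$$
This is a strictly positive measurable function evaluated along an orbit, so we have contradicted Poincaré recurrence. Hence $\lambda(B',\nu)<\lambda(B,\nu)$.

Take $0<\delta<\min\beta_j$. Give each $A^j$ the weight $\beta_j-\delta$, and adjoin $B'$ with weight $\delta$. Wherever the old variational functional is finite, it changes by $\delta(\lambda(B',\cdot)-\lambda(B,\cdot))\le0$. Elsewhere it remains $-\infty$. So the new functional vanishes at $\mu$ and is negative at every other ergodic measure. ∎

**Proposition 8.** *A system has only finitely many simple equilibrium states.*

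*Proof.* We first show that distinct simple equilibrium states $\mu,\nu$ satisfy
$$X_\mu\subset K_\nu\quad\text{or}\quad X_\nu\subset K_\mu.\tag{10}$$
Subscripts indicate which measure an object belongs to. Suppose the first inclusion fails. By the definition of $\varrho_\nu$ and invariance of $\mathcal X_\mu$, there is $\zeta\in\mathcal X_\mu$ with $[\zeta,\eta_\nu(x)]>0$ on a set of positive $\nu$-measure. For a.e. such $x$, (2) shows that $B_{x|n}\zeta^\otimes$ has norm $e^{n\lambda(B,\nu)+o(n)}$ and direction asymptotic to $\pm\xi_\nu(\sigma^nx)^\otimes$.

By (b), $q_\mu(\xi_\nu(\sigma^nx)^\otimes)\to0$ for these $x$. Ergodicity gives $\xi_\nu^\otimes\in K_\mu$ a.e. Since $K_\mu$ is closed and invariant, $X_\nu\subset K_\mu$. This proves (10).

Suppose there are infinitely many distinct simple equilibrium states $\mu_r$. Passing to a subsequence, assume $\mu_r\to\nu$. By (10) and Ramsey's theorem, we may also assume that either $X_{\mu_i}\subset K_{\mu_r}$ whenever $i<r$, or $X_{\mu_i}\subset K_{\mu_r}$ whenever $i>r$.

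Let $T_r$ be the closed span of the $X_{\mu_i}$ with $i<r$ in the first case, and with $i>r$ in the second. Put $S_r=\overline{T_r+X_{\mu_r}}$. By (a) and subadditivity,
$$\lambda(B,\mu_r)\le\frac1n\sum_{|w|=n}\mu_r[w]\log\|B_w\|_{S_r/T_r}.\tag{11}$$

For $r\ne r'$, either $S_r\subset T_{r'}$ or $S_{r'}\subset T_r$. If $\|B_w\|_{S_r/T_r}>\delta$ for infinitely many $r$, choose $z_r$ in the unit ball of $S_r$ with $\operatorname{dist}(B_wz_r,T_r)>\delta$. The points $B_wz_r$ are then more than $\delta$ apart. Hence
$$\limsup_r\|B_w\|_{S_r/T_r}\le\chi(B_w).$$

Each term of $\operatorname{ent}+\sum\beta_j\lambda(A^j,\cdot)$ is upper semicontinuous, and the sum is maximal at every $\mu_r$. So $\nu$ is an equilibrium state and each term converges to its value at $\nu$. Letting $r\to\infty$ in (11) gives
$$\lambda(B,\nu)\le\frac1n\int\log\chi(B_{x|n})\,d\nu\quad\text{for every }n.$$
But almost every ergodic component of $\nu$ is an equilibrium state, at which $B$ is quasi-compact. The limit of the right-hand side is therefore strictly smaller than $\lambda(B,\nu)$, a contradiction. ∎

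With the reduction in §2, this proves Theorem B(1).

## 5. The transfer operator

By the reduction and Proposition 7, we may now assume that the given ergodic measure $\mu$ is the unique equilibrium state of a system and is simple.

Fix $\alpha\in(0,1]$ with $2\alpha<\min\beta_j$. For a cone $Y$, let $\mathcal B(Y)$ be the Banach space of complex homogeneous functions on $Y$ that are $\alpha$-Hölder on $Y\cap D$. Its norm is the supremum plus the Hölder constant, both on $Y\cap D$. Homogeneity gives $\|L_w\|\le\Phi(w)$, so $L$ has spectral radius at most one.

**Lemma 9.** *For every cone $Y$ there are operators $\Gamma_wF=F(u_w)e_w$, with $u_w\in Y\cap D$ and $e_w\in\mathcal B(Y)$, such that*
$$\sum_{|w|=n}\|L_w-\Gamma_w\|\le C\gamma^n.$$
*In particular, the essential spectral radius of $L$ is less than one.*

*Proof.* If $\Phi(w)=0$, then $L_w=0$. Otherwise put
$$T_j=A_w^j/\|A_w^j\|,\qquad t=t_w=\max\{2^{-|w|},\ \max_j\omega(T_j)^{1/4}\}.$$
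For each $j$, the function $\Phi(w)\big(2\omega(A_w^j)/\|A_w^j\|^2\big)^{\alpha/4}$, taken as zero when $\Phi(w)=0$, is submultiplicative by Lemma 1. Its variational functional is negative at $\mu$ by simplicity, and at every other measure by uniqueness. By (F1) its pressure is negative. Thus $\sum_{|w|=n}\Phi(w)t_w^\alpha$ decays exponentially.

It remains to arrange $\|L_w-\Gamma_w\|\le C\Phi(w)t^\alpha$. If $t>1/4$, take $\Gamma_w=0$. Assume $t\le1/4$, and define a tuple $R$ as follows.

- If every $\zeta\in Y\cap D$ has $\|T_j\zeta_j\|\le t$ for some $j$, put $R=0$.
- Otherwise apply Lemma 1 at a point of $Y\cap D$ where all these norms exceed $t$. This gives $R_j=u_j\otimes\ell_j$ with $u\in Y\cap D$, $\|u_j\|=1$, $|\ell_j(z)|\le\|T_jz\|$ and $\|T_j-R_j\|\le2t^3$.

Set $\Gamma_wF=\Phi(w)F\circ R$. This is either zero or $\Phi(w)F(u)[\cdot,\ell]$. Let $\|F\|\le1$ and $G=F\circ T-F\circ R$. We must show that $\|G\|\le Ct^\alpha$.

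Rescaling the $j$-th coordinate shows that, on $\{\zeta\in Y\cap D:\|\zeta_j\|\le3t\}$,
$$|F|\le(3t)^{2\alpha},\qquad\operatorname{H\ddot ol}_\alpha(F)\le(3t)^{\beta_j-\alpha}\le(3t)^\alpha.\tag{12}$$
We have $\|G\|_\infty\le Ct^{2\alpha}$, by (12) when $R=0$ and by Hölder continuity otherwise. So it suffices to consider $\zeta,\zeta'\in Y\cap D$ at distance $s<t$.

Suppose that $\|T_j\zeta_j\|\le2t$ for some $j$, as is always the case when $R=0$. Then $T\zeta,T\zeta',R\zeta,R\zeta'$ all lie in the set in (12). Hence $|G(\zeta)-G(\zeta')|\le Ct^\alpha s^\alpha$.

Otherwise $|\ell_j(\zeta_j)|$ and $|\ell_j(\zeta'_j)|$ are at least $t/2$ for all $j$. Homogeneity gives
$$G(\zeta)=[\zeta,\ell]\big(F(u+\delta(\zeta))-F(u)\big),\qquad\delta(\zeta)_j=\frac{(T_j-R_j)\zeta_j}{\ell_j(\zeta_j)},$$
and likewise at $\zeta'$. Here $u+\delta(\zeta)$ is a rescaling of $T\zeta$, so it lies in $Y$. We have $\|\delta(\zeta)\|,\|\delta(\zeta')\|\le4t^2$ and $\|\delta(\zeta)-\delta(\zeta')\|\le12ts$. The norm of $[\cdot,\ell]$ is bounded independently of $w$. Again $|G(\zeta)-G(\zeta')|\le Ct^\alpha s^\alpha$. ∎

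### An eigenfunction

Let $\Omega$ be the support of the law of $\xi(x)$, and let $Y$ be the smallest cone containing $\Omega$. Put $\mathbf n(\zeta)=|\zeta|$. By (3) and Jensen's inequality,
$$\int L^n\mathbf n(\xi(x))\,d\mu\ge\int e^{S_ng}\,d\mu\ge1.$$
So the nonnegative functions $s(s-L)^{-1}\mathbf n=\sum_ns^{-n}L^n\mathbf n$ are unbounded in $\mathcal B(Y)$ as $s\downarrow1$. By Lemma 9 the resolvent is meromorphic near $1$. The leading Laurent coefficient of these functions at $s=1$ is a nonzero $h\in\mathcal B(Y)$ with $h\ge0$ and $Lh=h$.

Since $L_wh\le h$, the function $h$ cannot vanish identically on $\Omega$. By continuity, $h\circ\xi$ is not a.e. zero. Lemma 3 applies, so (4) holds with this $h$.

Let $\mathcal I$ be the space of $F\in\mathcal B(Y)$ with $|F|\le C_Fh$ for some constant $C_F$. For $F\in\mathcal I$, put
$$F^\circ(x)=\frac{F(\xi(x))}{h(\xi(x))},\qquad\rho(F)=\int F^\circ\,d\mu.$$
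By (4), $(LF)^\circ=\mathbb E(F^\circ\circ\sigma\mid\text{past})$. Hence $\rho(LF)=\rho(F)$.

For a set $S$ of words of equal length, let $[S]$ be the union of their cylinders and let $h_S=\sum_{w\in S}L_wh$. Then
$$0\le h_S\le h,\qquad(L^nh_S)^\circ(x)=\mu_x(\sigma^{-n}[S]),\qquad\rho(h_S)=\mu[S].\tag{13}$$

### The peripheral spectrum

Let $\Theta$ be the finite set of eigenvalues of $L$ of modulus one, and let $\Pi$ be the corresponding finite-rank spectral projection. Then $\|L^n(1-\Pi)\|\le C\gamma^n$.

For $F\in\mathcal I$ we have $|L^nF|\le C_Fh$. Thus $L^n\Pi F$ is bounded in a finite-dimensional space, and so
$$L^n\Pi F=\sum_{z\in\Theta}z^nF_z,\qquad LF_z=zF_z.$$
Each $F_z$ is the Cesàro limit of $z^{-n}L^nF$, so it belongs to $\mathcal I$. The function $F_z^\circ\circ\sigma$ has the same $L^2$ norm as its conditional expectation $zF_z^\circ$. Therefore $F_z^\circ\circ\sigma=zF_z^\circ$.

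By (13) and dominated convergence, the correlation of any two cylinders at time $n$ has the form $\sum_{z\in\Theta}c_zz^n+o(1)$. The mean ergodic theorem then shows that $(\sigma,\mu)$ has finitely many eigenvalues. They form a group, so they are the $p$-th roots of unity for some $p$.

If $\mu$ is totally ergodic, then $p=1$. In that case $F_z^\circ=0$ for $z\ne1$, and $F_1^\circ=\rho(F)$. Consequently
$$|L^nF(\xi)-\rho(F)h(\xi)|\le C\gamma^n\|F\|\qquad(F\in\mathcal I,\ \xi\in\Omega).\tag{14}$$
This holds first at a.e. $\xi(x)$, and then on all of $\Omega$ by continuity.

### Proof of Theorem B(2)

Choose $m$ with $\sum_{|u|=m}\|L_u-\Gamma_u\|\le1/2$. If the words of $S$ have length at least $m$, then $h_S=\sum_{|u|=m}L_uh_{S_u}$, where $S_u=\{v:uv\in S\}$. Hence
$$\|h_S\|\le\tfrac12\max_u\|h_{S_u}\|+\|h\|_\infty\sum_{|u|=m}\|e_u\|.$$
Induction on word length gives $\sup_S\|h_S\|<\infty$. By (13) and (14), each sum in Theorem B(2) is at most
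$$2\int\sup_S\big|\mu_x(\sigma^{-n}[S])-\mu[S]\big|\,d\mu(x)\le C\int\min\Big(1,\frac{\gamma^n}{h(\xi(x))}\Big)\,d\mu(x).$$
The last integral is $\rho(F)$ for $F=\min(h,\gamma^n\mathbf n)\in\mathcal I$, whose norm is bounded independently of $n$. Apply (14) to $F$ at a fixed $\xi\in\Omega$ with $h(\xi)>0$. This gives
$$\rho(F)h(\xi)\le\gamma^nL^n\mathbf n(\xi)+C\gamma^n\le\gamma^n(Z_n+C).$$
Since $Z_n=e^{o(n)}$, the exponential estimate follows. The generating partition by the symbol $x_0$ is therefore weak Bernoulli, and $\mu$ is Bernoulli by [FO]. ∎

### Proof of Theorem B(3)

The eigenvalues of $(\sigma,\mu)$ are the $p$-th roots of unity. So $\sigma$ cyclically permutes a partition into $p$ sets, on each of which $\sigma^p$ is weakly mixing.

Passing to $\sigma^p$ multiplies entropies, exponents and pressure by $p$. The $p$ conditional measures are therefore totally ergodic equilibrium states for the cocycles $M_p^j$ on the full shift of $p$-blocks. They are Bernoulli by (2).

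We conclude as in [M]. By Ornstein's theorem [O], each is isomorphic to the $p$-th power of a Bernoulli shift of entropy $\operatorname{ent}(\mu)$. The system $(\sigma,\mu)$ is the tower of height $p$ over this power. That tower is isomorphic to the product of the Bernoulli shift and the rotation on $p$ points. ∎

## 6. Proof of Theorem A

Now the system is finite-dimensional and $\mu$ is totally ergodic. We must turn the absolute error in (14) into a relative error. Let $f,\varrho,\theta$ be given by Proposition 4 for the present system.

**Step 1: comparison of $f$ and $h$.** By (4) and (5), $f(A_w\xi(x))\le C'(x)h(A_w\xi(x))$ for all $w$. Taking $w=x|n$ shows that $(f/h)\circ\xi$ is bounded along a.e. orbit. By ergodicity it is essentially bounded.

If $\mu_x[w]>0$, then (†) transfers this bound to $A_w\xi(x)$. If $\mu_x[w]=0$, both $f$ and $h$ vanish there. By continuity, $f\le Ch$ on $Y$. Thus $f\in\mathcal I$, and $\rho(f)>0$. The same two cases, together with (14), give
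$$L^mf(A_w\xi(x))\xrightarrow[m\to\infty]{}\rho(f)h(A_w\xi(x))\quad\text{for a.e. }x\text{ and all }w.\tag{15}$$

**Step 2: two families of boxes.** Let $\mathcal W'$ be the family given by Lemma 5 for $\varrho$. Let $\mathcal W$ be the family for the measure
$$\sum_u(2N)^{-|u|}\big(\theta^{|u|}A_u\xi(\cdot)\big)_*\mu.$$
Write $f_\eta=[\cdot,\eta]$. If $\eta\in\bigcup\mathcal W'$, Lemma 5 gives $f_\eta\le C|\eta|f$, so $f_\eta\in\mathcal I$. For such $\eta$ and every word $u$,
$$\int f_\eta(A_u\xi(x))\,d\mu\le\|h\|_\infty\,\rho(L_uf_\eta)\le\|h\|_\infty\,\rho(f_\eta).$$
Lemma 5 therefore yields, for $W\in\mathcal W$, $W'\in\mathcal W'$, $\zeta\in Y$ and $\eta\in\bigcup\mathcal W'$,
$$|\zeta|_{W'}\le Ch(\zeta),\qquad|\eta|_W\le C\rho(f_\eta).\tag{16}$$

**Step 3: a finite extension of $L$.** By Lemma 5, we can choose boxes $W\cdot a\in\mathcal W$ and $a\cdot W'\in\mathcal W'$ containing $A_aW$ and $A_a^*W'$ respectively. Extend these choices to a right action and a left action of words.

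Let $J_w$ be the zero-one matrix indexed by $\mathcal W\times\mathcal W'$ whose entry at $((W_0,W_0'),(W_1,W_1'))$ is one exactly when
$$W_0\cdot w=W_1,\qquad w\cdot W_1'=W_0'.\tag{17}$$
Then $J_{uv}=J_uJ_v$. Let $\mathbf L=\sum_aJ_a\otimes L_a$ act on $\mathcal B(\prod H_j)^{\mathcal W\times\mathcal W'}$, so that $\mathbf L^n=\sum_{|w|=n}J_w\otimes L_w$.

The $J_w$ are uniformly bounded. Hence $\mathbf L$ has spectral radius at most one and, by Lemma 9, essential spectral radius less than one. So $\mathbf L^n$ is an exponential polynomial plus $O(\gamma^n)$. Here an *exponential polynomial* is a finite sum $\sum z^nP_z(n)$ with $|z|=1$ and each $P_z$ a polynomial.

**Step 4: the relative estimate.** Fix a typical $\xi=\xi(x)$, a box $W_0\in\mathcal W$ containing it, and $\eta\in W_1'\in\mathcal W'$. By (8) and (16), for each $W_0'$ there is $\tilde\xi\in W_0$ agreeing with $\xi$ on $W_0'$, with $|\tilde\xi|\le Ch(\xi)$. By Hahn–Banach and (16), for each $W_1$ there is $\tilde\eta$ agreeing with $\eta$ on $W_1$, with $|\tilde\eta|\le C\rho(f_\eta)$.

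If (17) holds, then $A_w^*\eta\in W_0'$ and $A_w\tilde\xi\in W_1$. Hence
$$[A_w\xi,\eta]=[A_w\tilde\xi,\eta]=[A_w\tilde\xi,\tilde\eta].$$
Group the words of length $n$ according to the pair $(W_0',W_1)$. We obtain
$$L^nf_\eta(\xi)=\sum_{W_0',W_1}\Big((\mathbf L^n)_{(W_0,W_0'),(W_1,W_1')}f_{\tilde\eta}\Big)(\tilde\xi).$$
We have $\|f_{\tilde\eta}\|\le C|\tilde\eta|$, and evaluation at $\tilde\xi$ has norm at most $|\tilde\xi|$. Thus $L^nf_\eta(\xi)$ is an exponential polynomial in $n$, plus an error of size at most $C\gamma^n\rho(f_\eta)h(\xi)$. The constants do not depend on $\xi$ or $\eta$.

By (14), this sequence converges to $\rho(f_\eta)h(\xi)$. A convergent exponential polynomial is constant. Therefore
$$|L^nF(\xi)-\rho(F)h(\xi)|\le C\gamma^n\rho(F)h(\xi)\tag{18}$$
for every $F=f_\eta$ with $\eta\in\bigcup\mathcal W'$.

**Step 5: cylinders.** Inequality (18) is preserved by sums and by integration against positive measures. The union of $\mathcal W'$ carries $\varrho$ and is invariant under the adjoints. So (18) holds for
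$$F=L_vL^mf=\sum_{|w|=m}\int f_{A_{vw}^*\eta}\,d\varrho(\eta).$$
Let $m\to\infty$. By (15), and dominated convergence with the bound $L^mf\le Ch$, we obtain (18) for $F=\rho(f)L_vh$. By (13), this says
$$|\mu_x(\sigma^{-n}[v])-\mu[v]|\le C\gamma^n\mu[v]\quad\text{for a.e. }x.$$
Integrating over the pasts that end in $u$ proves Theorem A. ∎

## 7. An application and an example

### Repellers

Let $\Lambda$ be a transitive repeller of a $C^{1+\epsilon}$ map $\tau$ on a Riemannian $d$-manifold. Thus $\Lambda$ is compact, invariant and locally maximal, and $\tau$ is uniformly expanding on it. The singular value function is
$$\varphi^s(A)=\|\wedge^{\lfloor s\rfloor}A\|^{1+\lfloor s\rfloor-s}\,\|\wedge^{\lceil s\rceil}A\|^{s-\lfloor s\rfloor}\qquad(0\le s\le d),$$
with $\varphi^s(A)=|\det A|^{s/d}$ for $s>d$. For an invariant measure $\nu$ on $\Lambda$, put
$$\mathcal P_s(\nu)=\operatorname{ent}(\nu)+\lim_n\frac1n\int\log\varphi^s\big((D\tau^n)^{-1}\big)\,d\nu.$$
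The *singularity dimension* $s_0$ is the zero of $s\mapsto\sup_\nu\mathcal P_s(\nu)$.

**Corollary C.** *For each $s\ge0$, only finitely many ergodic measures maximise $\mathcal P_s$. The natural extension of each is isomorphic to a Bernoulli shift times a finite rotation. The same conclusions hold for the ergodic measures of Hausdorff dimension $s_0$.*

*Proof.* A Markov partition gives a finite-to-one Hölder coding by a subshift of finite type. Trivialise the pulled-back tangent bundle using local orthonormal frames on small cylinders. Apply Theorem B to the exterior powers of the inverse transpose of $D\tau$.

Ergodic measures on $\Lambda$ lift to ergodic measures with the same entropy and exponents. Factors and roots of Bernoulli shifts are Bernoulli [O], so a factor of a Bernoulli shift times a finite rotation again has that form.

Finally, the dimension of an ergodic measure $\nu$ is at most the zero of the decreasing function $s\mapsto\mathcal P_s(\nu)$ [FS]. A measure of dimension $s_0$ therefore maximises $\mathcal P_{s_0}$. ∎

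This answers Question 1 of [M] affirmatively for every transitive repeller whose Hausdorff dimension equals its singularity dimension, with no affinity or bunching assumption. It does not address repellers of smaller dimension.

### Failure of $\psi$-mixing for Hölder cocycles

Use the alphabet $\{0,1,2\}$ and take $k=d_1=\beta_1=1$. Set $M(x)=1$ if $x_0\ne2$. Set $M(x)=2^{5-n}$ if $x_0x_1\cdots$ begins with $20^n1^n2$ for some $n\ge1$. Set $M(x)=0$ in all other cases. This function is Hölder.

The periodic orbit of $201$ shows that $P\ge\frac13\log16>\log2$. So an ergodic equilibrium state charges the symbol $2$, and is carried by concatenations of the blocks $20^n1^n$. By Abramov's formula and Jensen's inequality, its blocks are independent, with probabilities $2^{5-n}e^{-(2n+1)P}$.

The block lengths have greatest common divisor one, so this measure is mixing. However, the words $u=20^{n+1}$ and $v=2$ have positive measure, while $\mu([u]\cap\sigma^{-|u|-n}[v])=0$ for every $n$. Thus Theorem A does not extend to all Hölder cocycles.

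## References

- **[A]** T. Austin, *Bernoullicity of unique equilibrium measures and differentiability of the pressure*, arXiv:2611.37709.
- **[BM]** J. Bochi and I. D. Morris, *Equilibrium states of generalised singular value potentials and applications to affine iterated function systems*, Geom. Funct. Anal. 28 (2018).
- **[BP]** C. Butler and K. Park, *Thermodynamic formalism of $GL_2(\mathbb R)$-cocycles with canonical holonomies*, arXiv:1909.11548.
- **[CP]** B. Call and K. Park, *Bernoulli property of subadditive equilibrium states*, arXiv:2109.10721.
- **[CFH]** Y.-L. Cao, D.-J. Feng and W. Huang, *The thermodynamic formalism for sub-additive potentials*, Discrete Contin. Dyn. Syst. 20 (2008).
- **[FK]** D.-J. Feng and A. Käenmäki, *Equilibrium states of the pressure function for products of matrices*, Discrete Contin. Dyn. Syst. 30 (2011).
- **[FS]** D.-J. Feng and K. Simon, *Dimension estimates for $C^1$ iterated function systems and repellers. Part I*, Ergodic Theory Dynam. Systems 43 (2023).
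- **[FO]** N. A. Friedman and D. S. Ornstein, *On isomorphism of weak Bernoulli transformations*, Adv. Math. 5 (1970).
- **[FLQ]** G. Froyland, S. Lloyd and A. Quas, *A semi-invertible Oseledets theorem with applications to transfer operator cocycles*, Discrete Contin. Dyn. Syst. 33 (2013).
- **[GL]** Y. Guivarc'h and É. Le Page, *Simplicité de spectres de Lyapounov et propriété d'isolation spectrale pour une famille d'opérateurs de transfert sur l'espace projectif*, in *Random Walks and Geometry*, de Gruyter, 2004.
- **[MV]** R. Mohammadpour and P. Varandas, *Statistical properties of equilibrium states for fiber-bunched matrix cocycles and applications*, arXiv:2508.05771.
- **[M]** I. D. Morris, *Totally ergodic generalised matrix equilibrium states have the Bernoulli property*, arXiv:2011.11497.
- **[O]** D. S. Ornstein, *Ergodic Theory, Randomness, and Dynamical Systems*, Yale University Press, 1974.
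- **[Pa]** K. Park, *Quasi-multiplicativity of typical cocycles*, arXiv:1903.03928.
- **[Pi]** M. Piraino, *The weak Bernoulli property for matrix Gibbs states*, arXiv:1806.05253.
- **[T]** P. Thieullen, *Fibrés dynamiques asymptotiquement compacts. Exposants de Lyapounov. Entropie. Dimension*, Ann. Inst. H. Poincaré Anal. Non Linéaire 4 (1987).
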